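\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Sp}{\mathrm S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\ve}{\varepsilon}
\newcommand{\hc}{\hat c}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fe}{\mathfrak e}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}

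\title{The periodic Lorentz gas beyond the Boltzmann-Grad time scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Boltzmann-Grad limit of the periodic Lorentz gas is uniform in the number of collisions. We also prove a superdiffusive invariance principle for all small scatterer radii, with no relation imposed between radius and time. Both results hold in every dimension. They rest on an exponential mixing estimate for the billiard map that is uniform in the radius and needs no hypothesis on the complexity of the singularities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The motion of a point particle among hard spheres centred on a lattice has been studied in two opposite regimes. When the radius $\rho$ of the spheres tends to zero and the number of collisions stays bounded, Marklof and Str\"ombergsson \cite{MS10,MS11} proved convergence to a random flight whose segments form a Markov process with memory two; see also Caglioti and Golse \cite{CG} for the plane. When $\rho$ is fixed and the time $t$ is large, the planar gas spreads at the rate $\sqrt{t\log t}$, by work of Sz\'asz and Varj\'u \cite{SV} and Dolgopyat and Chernov \cite{DC}. The present paper treats both regimes, and everything between them, for small $\rho$ in any dimension $d\ge2$.

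Fix a lattice $\cL\subset\R^d$ of covolume one and place an open ball of radius $\rho$ at each of its points. The particle moves with unit speed and is reflected specularly. Let $q(t)$ be its position and $Q(t)=\rho^{d-1}q(\rho^{1-d}t)$ its position in macroscopic coordinates. We write $\Sp$ for the unit sphere in $\R^d$, $\mathcal B^k$ for the unit ball in $\R^k$, and $\hat y=y/|y|$. As in \cite{MS11}, we consider two kinds of random initial data.
\begin{itemize}
\item \emph{Microscopic data.} The point $q(0)=q_0\notin\cL$ is fixed, and the velocity has an absolutely continuous law $\lambda$ on $\Sp$.
\item \emph{Macroscopic data.} The pair formed by $Q(0)$ and the velocity has an absolutely continuous law $\Lambda$ on $\R^d\times\Sp$, conditioned on $Q(0)$ lying outside the scatterers. We admit those $\rho$ for which this event has probability at least $\frac12$, which includes all small $\rho$.
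\end{itemize}

\subsection{The distribution of path segments}

Let $S_n^\rho\in\R^d$ be the $n$th straight segment of the path $Q$. Theorems 1.1 and 1.3 of \cite{MS11} state that, for either kind of data and each \emph{fixed} $n$, the vector $(S_1^\rho,\ldots,S_n^\rho)$ converges in law as $\rho\to0$. Call the limit process $(S_n)_{n\ge1}$. Our first result allows $n$ to depend on $\rho$ in any way. We write $d_{\rm LP}$ for the L\'evy-Prokhorov distance between the laws of two random vectors.

\begin{thm}\label{thmBG}
For microscopic or macroscopic data, and for every $N\ge1$,
\[
\lim_{\rho\to0}\ \sup_{n\ge0}\ d_{\rm LP}\big((S^\rho_{n+1},\ldots,S^\rho_{n+N}),(S_{n+1},\ldots,S_{n+N})\big)=0 .
\]
\end{thm}

\subsection{The joint limit of small radius and long time}

Let $\cL^*$ be the dual lattice. Put
\begin{equation}\label{Sigma}
\Sigma_\rho=\frac{\rho^{d-1}}{\vol(\Sp)}\sum_{\pm h}\frac{(1-2\rho|h|)_+^2}{|h|}\,(I-\hat h\otimes\hat h),
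\qquad
\bar\xi_\rho=\frac{1-\rho^d\vol(\mathcal B^d)}{\vol(\mathcal B^{d-1})},
\end{equation}
where the sum is over the primitive $h\in\cL^*$ up to sign. Primitive vectors have density $1/\zeta(d)$, so that
\[
\lim_{\rho\to0}\Sigma_\rho=\frac{2^{1-d}}{d^2(d+1)\zeta(d)}\,I .
\]
In particular $\Sigma_\rho$ is uniformly positive definite for small $\rho$.

\begin{thm}\label{thmIP}
There is $\rho_0=\rho_0(\cL)>0$ with the following property. Let $T_j\to\infty$, and let $\rho_j\in(0,\rho_0]$ be arbitrary. For macroscopic data and $\rho=\rho_j$, the random curves
\[
[0,1]\ni s\mapsto(\Sigma_{\rho_j}/\bar\xi_{\rho_j})^{-1/2}\,\frac{Q(sT_j)-Q(0)}{\sqrt{T_j\log T_j}}
\]
converge in law, in the uniform topology, to standard Brownian motion in $\R^d$. The same holds for microscopic data if $\rho_j\to0$.
\end{thm}

\begin{remark}
Marklof and T\'oth \cite{MT} proved the invariance principle in the iterated limit, first $\rho\to0$ and then $T\to\infty$, and asked about the joint limit. B\'alint, Bruin and Terhesiu \cite{BBT} proved central and local limit theorems in the joint limit for $d=2$, provided that the logarithm of the number of collisions dominates a non-explicit function of $\rho$. Theorem \ref{thmIP} answers the question of \cite{MT} for all joint limits and all $d$. For the random Lorentz gas, a range of joint limits was treated by Lutsko and T\'oth \cite{LT}.
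\end{remark}

\begin{remark}
The sequence $\rho_j$ may be constant. For $d\ge3$ this gives superdiffusion at a fixed radius, which to our knowledge was not known for any radius. The sum in \eqref{Sigma} runs over the principal horizons of Dettmann \cite{Det}, whose conjecture on the tail of the free path length was proved by N\'andori, Sz\'asz and Varj\'u \cite{NSV}.
\end{remark}

\subsection{Mixing of the billiard map}

Let $\rho w_k$ be the position of the $k$th collision relative to the centre of the scatterer, let $v_k$ be the outgoing velocity, and put $c_k=w_k\cdot v_k$. The billiard map $\mathcal T:(w_k,v_k)\mapsto(w_{k+1},v_{k+1})$ preserves the probability measure $\mu$ with density proportional to $(w\cdot v)_+$ on $\Sp\times\Sp$. The \emph{step} $y_k\in\cL$ is the vector from the centre of the $k$th scatterer to that of the next.

\begin{thm}\label{thmMix}
There is $\rho_0=\rho_0(\cL)>0$ such that the following holds for all $\rho\le\rho_0$, with constants $C$ and $\vartheta<1$ independent of $\rho$.
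\begin{enumerate}
\item[(i)] Under $\mu$, the joint law of $(y_k)_{k<0}$ and $(y_k)_{k\ge n}$ is within $C\vartheta^n$ in total variation of the product of its marginals.
\item[(ii)] For H\"older functions $\varphi,\psi$ on $\Sp\times\Sp$ of a given exponent, on which $C$ and $\vartheta$ may depend,
$|\Cov_\mu(\varphi,\psi\circ\mathcal T^n)|\le C\|\varphi\|_{\text{\rm H\"ol}}\|\psi\|_{\text{\rm H\"ol}}\,\vartheta^n$.
\end{enumerate}
\end{thm}

\begin{remark}
For $d=2$ and fixed $\rho$, part (ii) is due to Chernov \cite{Ch99}, following Young \cite{You}; the dependence on $\rho$ is left open in \cite{BBT}. For $d\ge3$, the mixing rates of Chernov \cite{Ch94} and B\'alint and T\'oth \cite{BT} assume finite horizon and a bound on the complexity of the singularities. According to N\'andori and T\'oth \cite{NT}, no billiard is known to satisfy the hypothesis of \cite{BT}.
\end{remark}

\begin{remark}
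We prove nothing for radii above $\rho_0$, and we give no rate in Theorem \ref{thmBG}. We treat hard spheres only, not the more general scattering maps of \cite{MS11}.
\end{remark}

\subsection{Outline of the paper}

Section \ref{secFree} collects lattice point estimates for a single flight. Section \ref{secIter} compares trajectories that visit the same scatterers, and bounds the sum of their Jacobians even when many collisions are almost tangential. The central step is Proposition \ref{propRegen}, which shows that a wave front soon returns to a regular state. Its proof borrows from Saussol's treatment of piecewise expanding maps \cite{Sau} the idea of summing local suprema of a density over small cubes near its discontinuities. As the expansion is very large, it suffices to control the singularities on average, and their complexity at a point plays no role. Section \ref{secLoss} deduces Theorem \ref{thmMix} by coupling, in the spirit of \cite{You}. Section \ref{secLong} finds the tail of the free path length uniformly in $\rho$, and shows that long flights do not cluster, as was done in \cite{SV,DC} for $d=2$ and fixed $\rho$. Section \ref{secConv} proves Theorems \ref{thmBG} and \ref{thmIP}.

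\section{Free flights}\label{secFree}

Implied constants, and the letter $C$, depend only on $\cL$. The letter $\alpha$ denotes a positive constant that depends only on $d$ and may decrease from one occurrence to the next. We always assume $\rho$ sufficiently small.

Flight $k$ is the segment between collisions $k$ and $k+1$. We denote its length by $\tau_k$; this index is shifted by one relative to \cite{MS11}. Then
\begin{equation}\label{motion}
y_k+\rho w_{k+1}-\rho w_k=\tau_kv_k,\qquad v_{k+1}-v_k=2c_{k+1}w_{k+1}.
\end{equation}
With $\delta(y)=\rho/|y|$ and $\delta_k=\delta(y_k)$, we have $\tau_k\asymp|y_k|\gg1$ and $|v_k-\hat y_k|\ll\delta_k$. The measure $\mu$ is invariant under time reversal and under $(w,v)\mapsto(-w,-v)$.

\subsection{Lattice points along a flight}

We use two classical facts about a lattice $\Gamma$ and a symmetric convex body $\cK$ with polar $\cK^\circ$. The \emph{flatness theorem} \cite[Ch.~VII]{Bar} says that if a translate of the interior of $\cK$ misses $\Gamma$, then $\cK$ has width $O(1)$ with respect to some non-zero $h\in\Gamma^*$. If $\Gamma$ has covolume one, then Poisson summation, applied to a majorant of $1_\cK$ with Fourier transform supported in $\cK^\circ$, gives
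\begin{equation}\label{poisson}
\#(\Gamma\cap\cK)\ll\vol(\cK)\,\#(\Gamma^*\cap\cK^\circ).
\end{equation}

\begin{lem}\label{lemTube}
Let $c$ be $c_k$ or $c_{k+1}$. Then $\rho^{d-1}\tau_k\ll c^{-2(d-1)}$, and $O(c^{-2(d-1)})$ lattice points lie within distance $O(\rho)$ of flight $k$.
\end{lem}

\begin{proof}
By time reversal we may take $c=c_k$. The line of flight passes at distance $\rho\sqrt{1-c^2}\le\rho(1-c^2/2)$ from the centre of the $k$th scatterer. Suppose that $z\in\cL\setminus\{0\}$ has $0\le z\cdot v_k\le\tau_k$, and that its component orthogonal to $v_k$ is shorter than $\rho c^2/2$. Then the translate of this scatterer by $z$ blocks the flight. So there is no such $z$, and Minkowski's theorem gives the first bound. It also follows that the lattice points near either half of the flight have $\rho c^2/2$-separated projections to $v_k^\perp$. This gives the second bound.
\end{proof}

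For $L\gg1$ and a large constant $C_1$, set
\[
\cN_L(v)=\#\{h\in\cL^*\setminus\{0\}:L|h\cdot v|+\rho|h|\le C_1\},\qquad\cG_L=\{v\in\Sp:\cN_L(v)\ge1\}.
\]
The open $\rho$-neighbourhood of a flight contains no lattice point. By the flatness theorem, if $|y_k|\ge L$, then $\cG_L$ contains $v_k$ and every $v$ within $\rho/L$ of $\hat y_k$.

\begin{lem}\label{lemCone}
Let $\cC\subset\Sp$ be a cap of radius $\omega$, and put $\xi=\rho^{d-1}L$.
\begin{enumerate}
\item[(i)] We have $\vol(\cG_L\cap\cC)\ll\xi^{-1}\omega^{d-2}(\omega+\rho^{1/2})$.
\item[(ii)] If $\omega\gg\rho/L$, the sum of $\delta(y)^{d-1}$ over all $y\in\cL$ with $L\le|y|<2L$ and $\hat y\in\cC$ is $\ll\omega^{d-2}(\omega\xi+\rho)$.
\item[(iii)] The part of this sum that comes from steps of flights is $\ll\omega^{d-2}(\omega\min(1,\xi)+\rho^{1/2})$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $u$ be the centre of $\cC$. A vector $h$ with $|h|\asymp M$ contributes to $\int_\cC\cN_L$ only if $|h\cdot u|\ll\omega M+1$. There are $O(M^{d-1}(\omega M+1))$ such vectors, and each contributes $O(\omega^{d-2}/(LM))$. Summing over dyadic $1\ll M\ll1/\rho$ gives
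\begin{equation}\label{Nint}
\int_\cC\cN_L\ll\xi^{-1}\omega^{d-2}(\omega+\rho^{1/2}),
\end{equation}
and hence (i). The sum in (ii) has $O(L(\omega L+1)^{d-1})$ terms, which proves (ii).

For (iii), replace $\delta(y)^{d-1}$ by the volume of the cap of radius $\rho/L$ about $\hat y$. This cap lies in $\cG_L$. By \eqref{poisson}, a point $v\in\cG_L$ lies in $O(\xi\cN_L(v))$ of these caps. Now apply \eqref{Nint} to a cap of radius $O(\omega)$, and combine the result with (ii).
\end{proof}

Sum (iii) over the dyadic $L$ allowed by Lemma \ref{lemTube}. For $\omega\ge\rho^{1/3}$ and $c\le1$ we obtain
\begin{equation}\label{firstflight}
\sum_{\hat y\in\cC}\delta(y)^{d-1}\ll\omega^{d-1}\log(2/c),
\end{equation}
where $y$ runs over the steps of flights with $\max(c_k,c_{k+1})\ge c/2$.

\subsection{Cells}

For $s=2^{-j}$, divide each face of $[-1,1]^d$ into cubes of side $s$ and project them radially to $\Sp$. We call the images \emph{$s$-cubes}; they are geodesically convex. We fix the parameters
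\[
\ve\in(\tfrac12\rho^{\sa},\rho^{\sa}],\qquad\gamma=\rho^{\sbb},\qquad\theta\in[\rho^{1/4},2\rho^{1/4}),\qquad\kappa=\tfrac1{100},
\]
where $\ve$ and $\theta$ are powers of two. The exponent $\sa\in(0,\frac1{10})$ is chosen so that the next lemma holds. Then $\sbb>0$ is chosen so small that $\gamma^{-A}\ve^\kappa\le\rho^\alpha$ for the finitely many exponents $A=A(d)$ that occur below. The $\ve$-cubes are called \emph{cells}.

Call $y\in\cL$ \emph{isolated} if $0$ and $y$ are the only lattice points within $4\rho$ of the segment $[0,y]$.

\begin{lem}\label{lemIso}
If $\sa$ is small enough, then $\sum\delta(y)^{d-1}\gg\ve^{d-1}$ for every cell $Z$, the sum being over isolated $y$ with $\hat y\in Z$ and $\dist(\hat y,\partial Z)\gg\ve$.
\end{lem}

\begin{proof}
After a signed permutation of the coordinates, $Z$ consists of the directions of the vectors $(1,x)$, with $x$ in a cube of side $\ve$. Let $g_x(z_1,z')=(\rho^{d-1}z_1,\rho^{-1}(z'-z_1x))$. Let $f_0\ge0$ be a fixed smooth bump function of small support, let $x_0$ be the centre of the cube, and put $f(x)=f_0((x-x_0)/\ve)$. By Kleinbock and Margulis \cite[Theorem 2.3]{KM}, there are $A,\nu>0$ depending only on $d$ such that
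\[
\int f(x)\psi(g_x\cL)\,dx=\int f\int\psi+O_\psi(\ve^d+\ve^{-A}\rho^\nu)
\]
for every smooth compactly supported function $\psi$ on the space of unimodular lattices, equipped with its Haar probability measure.

Consider the lattices whose only non-zero points in $[-2t,2t]\times\{|z'|\le5+4\sqrt d\}$ are $\pm z$, for some $z\in(t,\frac32t)\times\mathcal B^{d-1}$. For small fixed $t$ this set has an interior point, namely the rectangular lattice with first side $\frac54t$ and all other sides equal. Choose a non-zero $\psi\ge0$ supported in it. If $\sa$ is small, then $g_x\cL$ lies in this set for a set of $x\in\operatorname{supp}f$ of measure $\gg\ve^{d-1}$. For such $x$ the vector $y=g_x^{-1}z$ is isolated. Each $y$ arises from a set of $x$ of measure $O(\delta(y)^{d-1})$.
\end{proof}

\section{Iterated collisions}\label{secIter}

\subsection{Histories and margins}

Let $Z_k$ be the cell containing $v_k$, and call $\zeta_k=(y_{k-1},Z_k)$ the $k$th \emph{symbol}. We discard the null set of trajectories that have an infinite flight, a tangency, or a velocity on the boundary of a cell. Collision $k$ is \emph{good} if $\dist(Z_{k-1},Z_k)\ge\gamma$, and \emph{shallow} otherwise. In the first case $c_k\ge\gamma/2$, and in the second $c_k\le\gamma$.

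A \emph{source} $(w_0,Z_0)$ emits trajectories from the point $\rho w_0$, with $v_0\in Z_0$ distributed with density proportional to $(w_0\cdot v_0)_+$. The measure $\mu$ is a mixture of sources. For microscopic data we also allow a source at $q_0$, with uniform density on $Z_0$. In that case we set $w_0=0$ and $c_0=1$, measure $y_0$ from $q_0$, and consider only $|y_0|\ge1$. Then \eqref{motion} still holds, and so do Lemmas \ref{lemContr}--\ref{lemShadow} below with $w_0$ held fixed.

Let $t_0=0$, and let $0<t_1<t_2<\cdots$ be the good collisions. The $i$th \emph{block} consists of the flights $k$ with $t_{i-1}\le k<t_i$. A \emph{history} $H$ is a source together with the symbols up to a good collision $N=t_g$. We identify it with the set of trajectories that have these data.

\begin{defn}
The \emph{margin} $m_i$ of the $i$th block of a trajectory is the least of the following numbers:
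\begin{itemize}
\item $\gamma$ and $1/(t_i-t_{i-1})$;
\item the $c_k$ with $t_{i-1}\le k\le t_i$;
\item $\rho^{-1}$ times the distance from a flight of the block to a scatterer other than those it joins;
\item $\ve^{-1}\dist(v_k,\partial Z_k)$ for $t_{i-1}\le k<t_i$.
\end{itemize}
\end{defn}

\subsection{Contraction}

Consider two trajectories $x,x'$ with the same steps, and write $\Delta$ for the difference of corresponding quantities. Put $p_k=\Delta w_k\cdot\Delta v_k$. For unit vectors $u,u'$ one has $(tu-t'u')\cdot(u-u')=\frac12(t+t')|u-u'|^2$. Hence \eqref{motion} gives
\begin{equation}\label{mono}
p_{k+1}-p_k=\frac{\tau_k+\tau_k'}{2\rho}|\Delta v_k|^2+(c_{k+1}+c'_{k+1})|\Delta w_{k+1}|^2 .
\end{equation}
This is a finite-difference form of the usual monotonicity of dispersing fronts. If $x$ and $x'$ have the same source, then $p_0=0$, and therefore
\begin{equation}\label{front}
p_k\ge0,\qquad c_k|\Delta w_k|\le|\Delta v_k|,
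\end{equation}
and $v_k$ determines the trajectory.

Let $\Pi_k$ be the orthogonal projection to $v_k^\perp$. The impact parameter $\beta=\Pi_k(w_k-y_k/\rho)$ satisfies $w_{k+1}=\beta-c_{k+1}v_k$ and $c_{k+1}^2=1-|\beta|^2$. This gives the forward bound
\begin{equation}\label{forward}
|\Delta w_{k+1}|+|\Delta v_{k+1}|\ll c_{k+1}^{-1}\big(|\Delta w_k|+\delta_k^{-1}|\Delta v_k|\big).
\end{equation}

\begin{lem}\label{lemContr}
Let $x,x'$ have the same steps up to time $N$. Let $0=t_0<\cdots<t_g=N$, and suppose that $c,c'\ge\gamma/2$ at the times $t_1,\ldots,t_g$. Put
\begin{equation}\label{bi}
b_i=\theta^{i-1}|\Delta w_0|+\theta^{g-i}|\Delta v_N| .
\end{equation}
Then $|\Delta v_k|\ll\rho^{1/3}b_i$ for $t_{i-1}\le k<t_i$, and $|\Delta w_k|\ll(\gamma c_k)^{-1/2}b_i$ for $t_{i-1}\le k\le t_i$.
\end{lem}

\begin{proof}
Put $E_i=p_{t_i}-p_{t_{i-1}}$ for $1\le i\le g$. Also put $E_0=\gamma|\Delta w_0|^2$ and $E_{g+1}=|\Delta v_N|^2/\rho$. By \eqref{mono}, for $0\le i\le g$ we have $|\Delta w_{t_i}|^2\le E_i/\gamma$ and $|\Delta v_{t_i}|^2\ll\rho E_{i+1}$. Hence $|p_{t_i}|\ll(\rho E_iE_{i+1}/\gamma)^{1/2}$.

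Since $E_i\le|p_{t_i}|+|p_{t_{i-1}}|$, it follows that $E_i\le\nu\max(E_{i-1},E_{i+1})$ for $1\le i\le g$, where $\nu=C\rho/\gamma\le\theta^2$. Iteration gives
\[
E_i\le\max(\nu^iE_0,\nu^{g+1-i}E_{g+1}).
\]
Thus $E_i\ll b_i^2/\gamma$ and $E_{i-1}\ll\gamma b_i^2$ for $1\le i\le g$. The lemma now follows from \eqref{mono}.
\end{proof}

\subsection{Distortion and shadowing}

The trajectories from one source with given steps form a front. Its radius of curvature after collision $k$ is the operator $R_k$ with $\rho\,\Pi_k\,dw_k=R_k\,dv_k$, extended by $R_kv_k=0$. At a source, $R_0=0$. Write $R[u]=u\cdot Ru$ and $G_k=\frac\rho{2c_k}(I-w_k\otimes w_k)$. Differentiation of \eqref{motion} gives
\[
\rho\,dw_{k+1}=G_{k+1}(dv_{k+1}-dv_k),\qquad(R_k+\tau_kI+\Pi_kG_{k+1}\Pi_k)\,dv_k=\Pi_kG_{k+1}\,dv_{k+1}.
\]
It follows that the $R_k$ are symmetric and non-negative, and that
\begin{align}
R_{k+1}[u]&=\min_{u'\in\R^d}\big(R_k[u']+\tau_k|u'|^2+G_{k+1}[\Pi_{k+1}u-\Pi_ku']\big)\le\frac{\rho|u|^2}{2c_{k+1}},\label{Rrec}\\
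\Big|\det\frac{\partial v_k}{\partial v_{k+1}}\Big|&=\frac{(\rho/2)^{d-1}c_{k+1}^{3-d}\,\tau_k}{\det(R_k+\tau_kI+\Pi_kG_{k+1}\Pi_k)} .\label{Jac}
\end{align}
By these formulas, along a given trajectory the Jacobian $|\det\partial v_j/\partial v_k|$, $j<k$, can only increase if $R_j$ is replaced by $0$. We write $J_i=|\det\partial v_{t_{i-1}}/\partial v_{t_i}|$.

\begin{lem}\label{lemDist}
Let $x,x'$ have the same initial cell and the same symbols over $g$ blocks. Suppose that both have margins at least $m_i/2$, where $m_i\le\gamma$, and that they carry fronts with $R_0,R_0'\ge0$. Put $r_i=\|\Delta R_{t_i}\|$. Then, with $b_i$ as in \eqref{bi},
\[
r_i\le\theta r_{i-1}+O(b_im_i^{-3}),\qquad|\Delta\log J_i|\ll r_{i-1}m_i^{-2}+b_im_i^{-5}.
\]
\end{lem}

\begin{proof}
Write $b=b_i$ and $m=m_i$. By Lemma \ref{lemContr}, within block $i$ the quantities $w_k,v_k,c_k,\tau_k$ differ by $O(b/m)$. So the $G_k$ differ by $O(\rho b/m^3)$.

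For $t_{i-1}<k\le t_i$, iteration of \eqref{Rrec} expresses $R_k[u]$ as a minimum over vectors $u_j$, $t_{i-1}\le j<k$. The minimiser satisfies $\sum|u_j|^2\ll R_k[u]\le\rho|u|^2/c_k$. Insert the minimiser for each trajectory into the form for the other. With $c=\min(c_k,c_k')$ this gives
\[
\|\Delta R_k\|\ll(\rho/c)\,r_{i-1}+(1+\rho/c)\,b/m^3 .
\]
At $k=t_i$ we have $c\ge\gamma/2$, and the first claim follows.

In general $\|\Delta R_k\|\ll(r_{i-1}+b/m^3)/m$. The matrix in \eqref{Jac} is at least $\tau_kI\gg I$, so the logarithm of \eqref{Jac} changes by $O(\|\Delta R_k\|+b/m^3)$. The block has at most $2/m$ flights, and the second claim follows.
\end{proof}

\begin{lem}\label{lemShadow}
Let $x$ have $g$ blocks, with margins $m_i$, and let $N=t_g$. Let $w_0'\in\Sp$ and $v_N'\in Z_N$ be such that $b_i\le m_i^3$ for all $i$. Then there is a unique trajectory from $\rho w_0'$ with final velocity $v_N'$ and with the same initial cell and symbols as $x$. It depends continuously on $(w_0',v_N')$, and its margins are at least $m_i/2$.
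\end{lem}

\begin{proof}
Move $(w_0,v_N)$ to $(w_0',v_N')$ along geodesics. The set of parameters for which such a trajectory exists is open, because \eqref{Jac} does not vanish. For these parameters Lemma \ref{lemContr} gives $|\Delta w_k|\ll m_i^2$ and $|\Delta v_k|\ll\rho^{1/3}m_i^3$ on the flights of block $i$. Each flight therefore moves by $O(\rho m_i^2)$. Since $m_i\le\gamma$ is small and $\rho^{1/3}\le\ve$, the margins stay above $m_i/2$. So the set is also closed. Uniqueness and continuity follow from Lemma \ref{lemContr}.
\end{proof}

\subsection{Summing the Jacobians}

The \emph{type} $\hc_k$ of collision $k$ is the least power of two that is at least $c_k$. We consider two kinds of beam.
\begin{itemize}
\item For a point source on a scatterer, put $J^{(k)}=|\det\partial v_0/\partial v_k|$.
\item For a parallel beam with given $v_0$, let $\beta$ be the impact parameter at collision $1$ and put $J^{(k)}=|\det\partial\beta/\partial v_k|$. Here too $p_0=0$, so $v_k$ and the steps determine the trajectory.
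\end{itemize}

\begin{lem}\label{lemCount}
To the data $y_0,\ldots,y_{k-1}$ and $\hc_1,\ldots,\hc_k$ one can attach a weight $W$ independent of $\hc_k$, a number $\varpi\ge\hc_k$, and a cap of radius $O(\varpi)$, with the following properties. For every trajectory with these data, $v_k$ lies in the cap and $J^{(k)}\le C^kW\hc_k\varpi^{2-d}$. Moreover
\[
\sum_{y_1,\ldots,y_{k-1}}W\le\delta_0^{d-1}\prod_{j=1}^{k-1}C\hc_j\log(2/\hc_j),
\]
the sum being over the steps that occur with the given $y_0$ and types. For a parallel beam, $y_0$ and the factor $\delta_0^{d-1}$ are omitted.
\end{lem}

\begin{proof}
Let $B_j^-$ and $B_j^+$ be the curvature operators of the beam before and after collision $j$. We use the mirror formula, which is equivalent to \eqref{Rrec}. Up to a reflection it reads $B_j^+=B_j^-+K_j$, where $K_j$ has the eigenvalue $2/(\rho c_j)$ once and the eigenvalue $2c_j/\rho$ with multiplicity $d-2$. Define
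\[
A_j=\min_{0\le i<j}\Big(\frac\rho{|y_i|+\cdots+|y_{j-1}|}+\sum_{i<l<j}\hc_l\Big),
\]
with $|y_0|=\infty$ for a parallel beam. This number has two properties.

First, $v_{j-1}$ lies within $O(A_j)$ of a direction determined by the data in the definition of $A_j$. Indeed, let $i$ attain the minimum. Then $v_i,\ldots,v_{j-1}$ lie within $2\sum_{i<l<j}\hc_l$ of each other, and $\sum_{l=i}^{j-1}\tau_lv_l=\sum_{l=i}^{j-1}y_l+O(\rho)$. For a parallel beam and $i=0$, the direction is $v_0$.

Second, $\rho B_j^-\gg A_jI$. To see this, take an infinitesimal variation of the trajectory within the beam, with transverse displacement $e_l$ at collision $l$ and velocity variation $u_l$. The scalar product of displacement and velocity variation starts at $0$. It increases by $\tau_l|u_l|^2$ in flight $l$, and by at least $2c_l|e_l|^2/\rho$ at collision $l$. Let $i<j$ be the last index with $|e_i|\le|e_j|/2$. For a point source such an index exists, since $e_0=0$. We have $\sum_{l=i}^{j-1}\tau_l|u_l|\ge|e_j|/2$, so the Cauchy-Schwarz inequality gives
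\[
B_j^-[e_j]\ge\frac{|e_j|^2}4\Big(\frac1{\tau_i+\cdots+\tau_{j-1}}+\sum_{i<l<j}\frac{2c_l}\rho\Big).
\]
If the beam is parallel and there is no such index, the same bound holds with $i=0$ and $\tau_0=\infty$.

Thus all eigenvalues of $\rho B_j^+$ are $\gg A_j+\hc_j$, and the largest is at least $2/c_j$. Put $\omega_j=A_j+\hc_j+\delta_j$ and $\varpi=A_k+\hc_k$. Then
\[
\det(I+\tau_jB_j^+)^{-1}\ll W_j:=\hc_j\delta_j^{d-1}\omega_j^{2-d},\qquad\det(\rho B_k^+)^{-1}\ll\hc_k\varpi^{2-d}.
\]
The Jacobian $J^{(k)}$ is the product of the left-hand sides, taken over $1\le j<k$, times $(\rho/\tau_0)^{d-1}$ in the case of a point source. We may therefore take $W=\delta_0^{d-1}W_1\cdots W_{k-1}$.

It remains to sum over $y_{k-1},\ldots,y_1$ in this order. Given the earlier data and the dyadic size of $|y_j|$, the direction $\hat y_j$ lies in a cap of radius $O(\omega_j)$, and $\omega_j\ll1$. Lemma \ref{lemCone}(iii), summed over the dyadic $L\ll\rho^{1-d}\hc_j^{-2(d-1)}$, gives $\sum_{y_j}W_j\ll\hc_j\log(2/\hc_j)$.
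\end{proof}

\begin{cor}\label{corCount}
Let $\PP$ be the law of a parallel beam with uniform impact parameter, or the law of the continuation of a history whose last velocity has conditional density $O(\ve^{1-d})$. Let $\mathcal E\subset\Sp$ satisfy $\vol(\mathcal E\cap\cC)\le\Gamma\omega^{d-2}$ for all caps $\cC$, where $\omega$ is the radius of $\cC$. Then
\[
\PP(\text{the first $k$ types are }\hc_1,\ldots,\hc_k,\text{ and }v_k\in\mathcal E)\le\Gamma C^k(\hc_1\cdots\hc_k)^{1/2}.
\]
\end{cor}

\begin{proof}
Integrate the bound of Lemma \ref{lemCount} over $v_k$ and sum over the steps. For a history, first replace its radius of curvature by $0$, and then sum over $y_0$ by \eqref{firstflight} with $c=\hc_1$.
\end{proof}

Under $\mu$, the velocity $v_0$ and the next impact parameter are uniformly distributed, so $\mu$ is a mixture of parallel beams. Take $\mathcal E=\Sp$ and sum over the types. For $\mu$, and for the laws in the corollary, we obtain
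\begin{equation}\label{shallow}
\PP(\text{more than half of the collisions $1,\ldots,n$ are shallow})\le(C\gamma^{1/4})^n .
\end{equation}

\section{Regeneration}\label{secRegen}

\subsection{Regular histories}

\begin{defn}
A trajectory with $g$ blocks is \emph{$s$-clear} if $m_i\ge(\theta^{g-i}s)^\kappa$ for $1\le i\le g$. A history is \emph{regular} if it contains an $\ve^2$-clear trajectory.
\end{defn}

\begin{lem}\label{lemReg}
Let $H$ be a regular history with $g$ blocks and last cell $Z$.
\begin{enumerate}
\item[(i)] The last velocity $v$ parametrises $H$ and ranges over all of $Z$. All trajectories in $H$ have margins at least $\frac12(\theta^{g-i}\ve^2)^\kappa$.
\item[(ii)] Let $w_H(v)$ and $R_H(v)$ be the last values of $w_k$ and $R_k$, and let $f_H$ be the conditional density of $v$. Then $w_H$, $R_H$ and $\log f_H$ have Lipschitz constants $O(\ve^{-1/10})$. In particular $f_H\asymp\ve^{1-d}$.
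\item[(iii)] The source and the first $g-j$ blocks contribute $O(\theta^{j/2})$ to the oscillation of $\log f_H$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is Lemma \ref{lemShadow} with $\Delta w_0=0$ and $b_i\ll\theta^{g-i}\ve$. The bound for $w_H$ is \eqref{front}. Apply Lemma \ref{lemDist} with $m_i=(\theta^{g-i}\ve^2)^\kappa$ and $b_i=\theta^{g-i}|\Delta v|$. This gives $r_i\ll b_im_i^{-3}$ and
\[
|\Delta\log J_i|\ll\theta^{0.95(g-i)}\ve^{-1/10}|\Delta v| .
\]
The bound for $i=1$ also holds for $\Delta\log c_0$. Since $f_H$ is proportional to $c_0J_1\cdots J_g$, parts (ii) and (iii) follow.
\end{proof}

For regular $H$, let $\PP_H$ be the conditional law of the continuation, with time reset to $0$. Under $\PP_H$ or $\mu$, let $\ft\ge1$ be the first good collision at which the history contains an $\ve$-clear trajectory. This time is determined by the history, and the history at time $\ft$ is regular. Repeating the construction defines a sequence of \emph{regeneration times}.

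\begin{prop}\label{propRegen}
Under $\mu$, and under $\PP_H$ for every regular $H$, we have $\PP(\ft>n)\le\rho^{\alpha n}$ for all $n\ge1$.
\end{prop}

Summing over the last regeneration time up to $n$, we deduce that for $n\ge0$ and $j\ge1$,
\begin{equation}\label{nogap}
\PP(\text{there is no regeneration time in }(n,n+j])\ll\rho^{\alpha j}.
\end{equation}

\subsection{Blocks with small margin}

Let $H$ be a history, not necessarily regular, or a source on a scatterer. For a continuation $x$ by one block, let $m(x)$ be the margin of that block. Let $J(x)$ be its Jacobian computed with initial radius of curvature $0$, multiplied by $c_0$ if $H$ is a source.

\begin{lem}\label{lemBdry}
There is $\alpha_0>0$ such that, for every such $H$ and every dyadic $s\le\ve$,
\[
\sum_{\fb}\sum_Qs^{d-1}\sup J(x)\ll\rho^\alpha(s/\ve)^{\alpha_0}\ve^{d-1}.
\]
Here $\fb$ runs over the symbol sequences of one block and $Q$ over the $s$-cubes. The supremum is over the $x\in H\fb$ with last velocity in $Q$ and $m(x)<s^\kappa$.
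\end{lem}

\begin{proof}
Put $\eta=s^\kappa$. Number the flights of the new block $0,\ldots,r-1$, and let $Z$ be the last cell of $H$.

\emph{Step 1: Near tangencies.} Fix the steps before flight $k$, and a lattice vector $z$ measured from the centre of the $k$th scatterer. Consider the continuations whose $k$th flight passes within $\eta\rho$ of the scatterer at $z$ without ending on it. We claim that their velocities $v_k$ can be covered by $O(\eta^{2-d})$ sets of diameter $O(\eta\delta(z))$.

Write the closest point of the flight as $\rho w_k+tv_k=z+\rho e$. Then $e\perp v_k$, $1\le|e|\le1+\eta$ and $t\asymp|z|$. For two such trajectories, \eqref{front} gives $\rho\,\Delta e\cdot\Delta v_k\ge\frac12(t+t')|\Delta v_k|^2$. Hence $|\Delta v_k|\ll\delta(z)|\Delta e|$.

Write $e=e_1\hat z+e_2u$, with $e_2>0$ and $u\perp\hat z$ a unit vector. Since $e\perp v_k$ and $|v_k-\hat z|\ll\delta(z)$, we have $e_1\ll\delta(z)$ and $|\Delta e_1|\ll\delta(z)|\Delta e|$. Then $|\Delta e_2|\ll\eta+|\Delta e_1|$, and so $|\Delta e|\ll|\Delta u|+\eta$. The claim follows by covering the $(d-2)$-sphere of vectors $u$ with sets of diameter $\eta$.

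\emph{Step 2: The case $r=1$ and $c_0\ge\gamma/2$.} Here $J\ll\gamma^{-d}\delta_0^{d-1}$ by \eqref{Jac}. For each pair $(y_0,Q)$ that occurs, choose one trajectory, and take the cap of radius $s\delta_0$ about its velocity $v_0$.

These caps have overlap at most $\gamma^{-O(1)}$. Indeed, the steps whose caps contain a given point all lie within $O(\rho)$ of the longest of the corresponding flights. By Lemma \ref{lemTube} there are $\gamma^{-O(1)}$ of them. For a given step, \eqref{front} and \eqref{forward} confine $v_1$ to a set of diameter $O(s/\gamma)$.

Since $\eta<\gamma/2$, a margin below $\eta$ means that $v_0$ is within $\eta\ve$ of $\partial Z$, or that the flight passes within $\eta\rho$ of another scatterer $z$. In the latter case $|z|\ll|y_0|\ll\rho^{1-d}\gamma^{-2(d-1)}$, and $\hat z$ is within $O(\ve)$ of $Z$. By Step 1 and Lemma \ref{lemCone}(ii), the union of the caps has volume
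\[
\ll\eta\ve^{d-1}+\eta\sum_z\delta(z)^{d-1}\ll\gamma^{-O(1)}\eta\ve^{d-1}.
\]
This case therefore contributes $\ll\gamma^{-O(1)}\ve^\kappa(s/\ve)^\kappa\ve^{d-1}$, which is acceptable by the choice of $\sbb$.

\emph{Step 3: The remaining cases.} Now $r\ge2$, or $H$ is a source and $c_0<\gamma/2$. Fix the steps and the types $\hc_0,\ldots,\hc_{r-1}$, and put $D=\prod_{k=0}^{r-1}(\rho\hc_k)^{-1}$. Given $Q$, Lemma \ref{lemContr} determines each intermediate velocity up to $O(\rho^{1/3}s)$. So there are at most $C^r$ choices for the intermediate cells. By Lemma \ref{lemCount}, the Jacobian is at most $C^rWc_r^{3-d}$, where $c_r\asymp\dist(Q,\hat y_{r-1})$. We claim that, for some $A=A(d)$,
\begin{equation}\label{cubes}
\sum_Qs^{d-1}\dist(Q,\hat y_{r-1})^{3-d}\ll\min(1,\eta D^A),
\end{equation}
where the sum is over the cubes that occur.

The bound $O(1)$ holds because $|v-\hat y_{r-1}|^{3-d}$ is integrable on $\Sp$. For the other bound we may assume $\eta<1/(2D)$. Then a margin below $\eta$ is caused by some $v_k$ near the boundary of a cell, or by a near tangency of some flight $k$. By Lemma \ref{lemTube}, there are at most $D^{O(1)}$ choices of $k$ and of the scatterer involved. In either case, using Step 1, the velocities $v_k$ are covered by $D^{O(1)}\eta^{2-d}$ sets of diameter $O(\eta)$. By \eqref{front}, \eqref{forward} and Lemma \ref{lemTube}, each of these sets gives a set of last velocities of diameter at most $\eta D^{O(1)}$. Since $s\le\eta$ and $c_r\ge\gamma/2$, this proves \eqref{cubes}.

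Put $\alpha_1=\sbb/(10A)$, so that \eqref{cubes} is $\ll\eta^{\alpha_1}D^{\sbb/10}$. Sum over the steps by Lemma \ref{lemCount} and \eqref{firstflight}, and then over the types. Apart from the factor $\eta^{\alpha_1}\ve^{d-1}$, the result is a product over $k=0,\ldots,r-1$. Each index $k\ge1$ contributes
\[
\ll\sum_{\hc\le2\gamma}\hc\log(2/\hc)(\rho\hc)^{-\sbb/10}\ll\gamma^{0.7}.
\]
So does the index $0$ if $c_0<\gamma/2$, since $J$ then contains the factor $c_0$. Otherwise the index $0$ contributes $O(\gamma^{-0.3})$. At least one factor is of the first kind. The sum over $r$ is therefore $\ll\gamma^{0.4}\eta^{\alpha_1}\ve^{d-1}$, and the lemma holds with $\alpha_0=\kappa\alpha_1$.
\end{proof}

\subsection{Proof of Proposition \ref{propRegen}}

We start from $\PP_H$, or from a source with density $\ve^{1-d}c_0$. Note that $\mu$ is a mixture of the latter measures with bounded total weight. For an extension $H'$ by $i$ blocks, let $\tilde f_{H'}(x)$ be the unnormalised density of its last velocity. Call $H'$ \emph{alive} if $\ft$ has not occurred by its end. For $i\ge1$ and dyadic $s\le\ve$, set
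\[
Y_i(s)=\sum_{H'}\sum_Qs^{d-1}\sup\{\tilde f_{H'}(x):x\text{ has last velocity in $Q$ and is not $s$-clear}\}.
\]
Here $Q$ runs over the $s$-cubes, and $H'$ over the extensions by $i$ blocks that were alive after $i-1$ blocks. No trajectory in an alive history is $\ve$-clear. Hence
\[
\sum_{H'\text{ alive}}\ve^{d-1}\sup\tilde f_{H'}\le Y_i(\ve),
\]
and the probability of being alive after $i$ blocks is $O(Y_i(\ve))$.

If $x$ is not $s$-clear, then either its last margin is below $s^\kappa$, or it was not $\theta s$-clear one block earlier. For $i=1$ the second alternative cannot occur, by Lemma \ref{lemReg}(i). So Lemma \ref{lemBdry} gives $Y_1(s)\ll\rho^\alpha(s/\ve)^{\alpha_0}$. For $i\ge2$ we claim that
\begin{equation}\label{LY}
Y_i(s)\ll Y_{i-1}(\theta s)+\rho^\alpha(s/\ve)^{\alpha_0}Y_{i-1}(\ve).
\end{equation}

Write $H'=H''\fb$, so that $\tilde f_{H'}(x)\le\tilde f_{H''}(x)J(x)$. By Lemma \ref{lemBdry}, the trajectories with last margin below $s^\kappa$ contribute the second term of \eqref{LY}.

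For the other trajectories, choose for each triple $(H'',\fb,Q)$ one $x$ that attains the supremum up to a factor $2$. Group these according to $H''$ and the $\theta s$-cube $Q''$ that contains the velocity at the start of $\fb$. They are not $\theta s$-clear at that time. So it suffices to show, for each group, that
\begin{equation}\label{group}
\sum_xs^{d-1}J(x)\ll(\theta s)^{d-1}.
\end{equation}

By \eqref{front}, the positions $w$ at the start of $\fb$ lie, within one group, at distance $O(\theta s/\gamma)\le s$ from a single point $w_*$. Apply Lemmas \ref{lemContr}--\ref{lemShadow} to the block $\fb$ alone, with $b_1\ll s$ and margin at least $s^\kappa$. They show that every last velocity in $Q$ is attained by a trajectory from $\rho w_*$ with symbols $\fb$. Its Jacobian is $\asymp J(x)$, and its initial velocity is within $O(\rho^{1/3}s)$ of $Q''$. These initial velocities thus form a set of volume $\gg s^{d-1}J(x)$ in a cap of radius $O(\theta s)$. The sets belonging to distinct pairs $(\fb,Q)$ are disjoint. This proves \eqref{group}, and hence \eqref{LY}.

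By \eqref{LY}, the quantity $\sup_s(\ve/s)^{\alpha_0}Y_i(s)$ is multiplied by $O(\theta^{\alpha_0}+\rho^\alpha)$ at each step. Hence $Y_i(\ve)\le\rho^{\alpha i}$. If $\ft>n$, then either the history is alive after $\lceil n/2\rceil$ blocks, or more than half of the first $n$ collisions are shallow. An application of \eqref{shallow} completes the proof. \qed

\section{Loss of memory}\label{secLoss}

\begin{prop}\label{propLoss}
There is $\vartheta<1$, independent of $\rho$, such that for every regular $H$ the laws of $(\zeta_k)_{k>n}$ under $\PP_H$ and under $\mu$ differ by $O(\vartheta^n)$ in total variation.
\end{prop}

Fix a function $F$ of finitely many symbols, with $|F|\le1$ and $\int F(\zeta_1,\zeta_2,\ldots)\,d\mu=0$. For regular $H$ and $n\ge0$, put
\[
U_n(H)=\EE_HF(\zeta_{n+1},\zeta_{n+2},\ldots),\qquad a_n=\sup_H|U_n(H)| .
\]
Put $a_n=1$ for $n<0$, and $a_n^*=\max_{t\ge1}2^{-t}a_{n-t}$. We must show that $a_n\ll\vartheta^n$. We shall use repeatedly that, given a regular history reached at time $t\ge1$, the conditional expectation of $F(\zeta_{n+1},\ldots)$ has modulus at most $2^ta_n^*$.

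\subsection{Two lemmas on nearby histories}

Two regular histories form a \emph{pair of level $0$} if their last two cells agree. They form a \emph{pair of level $\ell$} if they arise from a pair of level $0$ by appending the same sequence of at least $\ell$ blocks.

\begin{lem}\label{lemClose}
For a pair $H,H'$ of level $\ell$, the functions $w_H$, $R_H$, $\log f_H$ differ from $w_{H'}$, $R_{H'}$, $\log f_{H'}$ by at most $\eta_\ell:=\ve^{1/3+\ell/200}$.
\end{lem}

\begin{proof}
At the last collision $w=(v-u)/|v-u|$, where the incoming velocity $u$ lies in the common previous cell. So the $w$'s differ by $O(\ve/\gamma)$. The $R$'s are $O(\rho/\gamma)$, and both densities are constant up to a factor $1+O(\ve^{9/10})$. All three differences are thus $O(\ve^{1/2})$, which suffices for $\ell\le20$.

For $\ell>20$, compare the two trajectories with last velocity $v$ along their last $\ell$ blocks. Lemmas \ref{lemContr} and \ref{lemDist} apply with $b_i\le2\theta^{i-1}$ and $m_i=m:=(\theta^\ell\ve^2)^\kappa$. They give $r_i\ll i\theta^{i-1}m^{-3}$ and
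\[
\sum_{i>\ell/2}|\Delta\log J_i|\ll\ell\,\theta^{\ell/2-2}m^{-5}\ll\theta^{\ell/4}.
\]
By Lemma \ref{lemReg}(iii), the earlier blocks contribute constants up to $O(\theta^{\ell/4})$, and the constants cancel on normalisation. So all three differences are $O(\theta^{\ell/4})$, which suffices.
\end{proof}

\begin{lem}\label{lemCouple}
For a pair $H,H'$ of level $0$, we have $|U_n(H)-U_n(H')|\ll\rho^\alpha a_n^*$.
\end{lem}

\begin{proof}
Consider more generally a pair $H,H'$ of level $\ell$, reached at time $t\ge0$. Write $U$ for the conditional expectation of $F(\zeta_{n+1},\ldots)$ given a history. Put $\ell'=1+\lfloor\sa\ell/200\rfloor$. Call a word $\fe$ \emph{matched} if it is a possible sequence of symbols up to $\ft$ under $\PP_H$ and has length $|\fe|\le\ell'$. By Lemma \ref{lemShadow}, all trajectories in $H\fe$ then have new margins at least $\frac12(\theta^{\ell'-1}\ve)^\kappa\ge\eta_\ell^{1/20}$. We claim that $H'\fe$ is regular and that
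\begin{equation}\label{match}
\PP_{H'}(\fe)=\big(1+O(\eta_\ell^{1/2})\big)\PP_H(\fe).
\end{equation}

Take $x\in H\fe$ with last velocity $v$, and let $(w_0,v_0)$ be its state at the start of $\fe$. If $|w'-w_0|\le2\eta_\ell$, then Lemma \ref{lemShadow} provides a trajectory from $\rho w'$ with symbols $\fe$ and last velocity $v$. Its initial velocity is $V(w')=v_0+O(\rho^{1/3}\eta_\ell)$. By Lemmas \ref{lemReg} and \ref{lemClose}, the continuous map $w'\mapsto w_{H'}(V(w'))$ sends the cap $|w'-w_0|\le2\eta_\ell$ to itself. A fixed point gives a trajectory $x'\in H'\fe$ with last velocity $v$.

The new margins of $x'$ are at least half those of $x$. Together with Lemma \ref{lemReg}(i) for the old blocks, this shows that $x'$ is $\ve^2$-clear. At the start of $\fe$, the radii of curvature and the logarithms of the densities differ by $O(\eta_\ell)$. Lemma \ref{lemDist}, with $b_i\le2\theta^{i-1}\eta_\ell$, shows that the logarithms of the Jacobians of $\fe$ differ by $O(\eta_\ell^{3/4})$. Integration over $v$ gives \eqref{match}.

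Under $\PP_H$, the unmatched words have total weight $\EE_H(2^\ft;\ft>\ell')\ll(2\rho^\alpha)^{\ell'}$. Under $\PP_{H'}$, the event that no matched word occurs depends only on the first $\ell'$ symbols. By \eqref{match} it has probability $O(\rho^{\alpha\ell'}+\eta_\ell^{1/2})$. On this event we condition at the first regeneration time $\ft'>\ell'$. By \eqref{nogap} we have $\EE_{H'}4^{\ft'}\ll4^{\ell'}$, so the Cauchy-Schwarz inequality bounds the expectation of $2^{\ft'}$ over this event by $O(\rho^{\alpha(\ell+1)})$. Altogether,
\[
U(H)-U(H')=\sum_{\fe\text{ matched}}\PP_H(\fe)\big(U(H\fe)-U(H'\fe)\big)+O\big(2^t\rho^{\alpha(\ell+1)}a_n^*\big).
\]

The pairs on the right have level $\ell+1$, and $\sum_\fe\PP_H(\fe)2^{|\fe|}\le3$. Iterate this identity, starting from $\ell=t=0$. The main term vanishes once the common word contains all the symbols on which $F(\zeta_{n+1},\ldots)$ depends. The errors add up to $O(a_n^*\sum_{\ell\ge0}3^\ell\rho^{\alpha(\ell+1)})$.
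\end{proof}

\subsection{Proof of Proposition \ref{propLoss}}

Let $H$ be regular with last cell $Z$, and let $Z'$ be a cell with $\dist(Z,Z')\ge\frac12$. We first show that
\begin{equation}\label{doeblin}
\PP_H(Z_1=Z')\gg\ve^{d-1}.
\end{equation}
Take $y$ as in Lemma \ref{lemIso}, and $v'\in Z'$. The map that sends $v$ to the direction of
\[
y+\rho\,\frac{v'-v}{|v'-v|}-\rho\,w_H(v)
\]
preserves a cap of radius $O(\delta(y))$ about $\hat y$, so it has a fixed point. As $y$ is isolated, this gives a continuation of $H$ with step $y$ and outgoing velocity $v'$. By \eqref{Jac}, it contributes $\asymp\ve^{1-d}\delta(y)^{d-1}$ to the density of $v_1$ at $v'$. Summing over $y$ and integrating over $Z'$ proves \eqref{doeblin}.

Let $\mathcal A$ be the event that $1,2,3$ are all regeneration times. It has probability $1-O(\rho^\alpha)$. Apply \eqref{doeblin} three times, with $Z_1$ ranging over the cells at distance at least $\frac12$ from both $Z$ and $Z_2$. Up to an error of total mass $O(\rho^\alpha)$, the law of $(Z_2,Z_3)$ on $\mathcal A$ gives mass $\gg\ve^{2(d-1)}$ to each pair of cells at distance at least $\frac12$. Hence, for any two regular histories, these laws have a common part of mass at least $p$, where $p>0$ is independent of $\rho$.

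Let $o_n$ be the oscillation of $U_n$ over all regular histories. By Lemma \ref{lemCouple}, on $\mathcal A$ the value of $U_{n-3}$ at time $3$ is a function of $(Z_2,Z_3)$ up to $O(\rho^\alpha a_n^*)$. Off $\mathcal A$, we condition at the first regeneration time after $3$ and use \eqref{nogap} as above. This gives
\begin{equation}\label{osc}
o_n\le(1-p)\,o_{n-3}+O(\rho^\alpha a_n^*)\qquad(n\ge3).
\end{equation}
Next, condition at $\ft$ in the identity $\int F(\zeta_{n+2},\ldots)\,d\mu=0$. By Proposition \ref{propRegen}, an average of $U_n$ is $O(\rho^\alpha a_n^*)$. Hence
\begin{equation}\label{sup}
a_n\le o_n+O(\rho^\alpha a_n^*).
\end{equation}

Choose $\vartheta\in(\frac12,1)$ with $\vartheta^3>1-p$. The bounds $o_n\le16\vartheta^n$ and $a_n\le32\vartheta^n$ are trivial for $n\le2$. For small $\rho$, they follow for all $n$ by induction from \eqref{osc} and \eqref{sup}. \qed

\subsection{Proof of Theorem \ref{thmMix}}

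By stationarity, we may start from a mixture of sources at any negative time. By \eqref{nogap}, there is a regeneration time in $(0,n/2]$ outside an event of probability $O(\rho^{\alpha n})$. Condition on the history at the first such time and apply Proposition \ref{propLoss}. Letting the starting time tend to $-\infty$, we obtain (i), even for the sequence of symbols.

For (ii), note that outside a set of measure $O(\rho^{\alpha k})$ we have $c_0\ge\theta^{k/4}$, and at least half of the collisions in each of $(-k,0]$ and $(0,k]$ are good. This follows from \eqref{shallow}. Apply Lemma \ref{lemContr} from time $-k$ to the last good collision up to time $k$. For $k\ge8$ it shows:
\begin{equation}\label{cyl}
\begin{gathered}
\text{outside a set of measure $O(\rho^{\alpha k})$, the symbols $\zeta_j$ with $|j|\le k$}\\
\text{determine $(w_0,v_0)$ up to $O(\rho^{\alpha k})$.}
\end{gathered}
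\end{equation}
So a H\"older function is exponentially close in $L^1(\mu)$ to its conditional expectation given these symbols. Now take $k=\lfloor n/3\rfloor$ and apply (i) for the symbols. \qed

\section{Long flights}\label{secLong}

Put $X_k=\rho^{d-1}y_k$. In this section $\EE$ and $\Cov$ refer to $\mu$.

\subsection{The tail of the free path length}

The order of magnitude in the next proposition goes back to Bourgain, Golse and Wennberg \cite{BGW}. For the asymptotics at fixed $\rho$, see \cite{Det,NSV}. We need uniformity in $\rho$.

\begin{prop}\label{propTail}
For $\xi\ge1$,
\begin{equation}\label{tail}
\EE\big(v_0\otimes v_0\,(\rho^{d-1}\tau_0-\xi)_+\big)=\xi^{-1}\Sigma_\rho+O(\xi^{-1-\alpha}).
\end{equation}
Consequently $\mu(|X_0|>\xi)\ll\xi^{-2}$, and $\EE(X_0\otimes X_0;|X_0|\le R)=2\Sigma_\rho\log R+O(1)$ for $R\ge1$.
\end{prop}

\begin{proof}
Put $L=\rho^{1-d}\xi$, and let $\cK$ be the open $\rho$-neighbourhood of the segment $[0,L]v$. Let $P(v)$ be the probability that $q+\cK$ misses $\cL$, where $q$ is uniform on $\R^d/\cL$. Expressing Liouville measure in collision coordinates gives
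\begin{equation}\label{santalo}
\int_\Sp P(v)\,v\otimes v\,dv=\vol(\mathcal B^{d-1})\vol(\Sp)\,\EE\big(v_0\otimes v_0\,(\rho^{d-1}\tau_0-\xi)_+\big).
\end{equation}
In the same way, $L=0$ gives $\EE(\rho^{d-1}\tau_0)=\bar\xi_\rho$. We may therefore assume that $\xi$ is large.

Put $K=\xi^{1/(2d+1)}$. The width of $\cK$ with respect to $h\in\cL^*$ is $\chi_h=L|h\cdot v|+2\rho|h|$. Suppose that, up to sign, at most one primitive $h$ has $\chi_h\le K$. We claim that then
\begin{equation}\label{sandwich}
\sum_{\pm h}(1-\chi_h)_+\le P(v)\le\sum_{\pm h}\big(1-(1-C/K)\chi_h\big)_+ .
\end{equation}
The lower bound is the probability that $q+\cK$ misses all the hyperplanes $\{z:h\cdot z\in\mathbb Z\}$.

For the upper bound, suppose that $q+\cK$ misses $\cL$. By the flatness theorem, $\chi_h\ll1$ for some primitive $h$. Choose linear coordinates in which $\cK$ is comparable to the unit ball. The dual of $\cL\cap h^\perp$ is the projection of $\cL^*$ along $h$. Its non-zero vectors have length $\gg K$, since a shorter one would lift to a second dual vector of width at most $K$. By the flatness theorem in $h^\perp$, the lattice is $O(1/K)$-dense in each of the hyperplanes. So $q+\cK$, shrunk about its centre by the factor $1-C/K$, misses them all. This proves \eqref{sandwich}.

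At the remaining $v$, each of the three quantities in \eqref{sandwich} is at most the number of independent pairs $h,h'$ with $\chi_h,\chi_{h'}\le K$. If $d=2$ there is no such pair, as it would have $|h\wedge h'|\ll K^2/\xi$. If $d\ge3$, a given pair occurs for a set of $v$ of volume $O(K^2L^{-2}|h\wedge h'|^{-1})$, and $|h|,|h'|\le M:=K/\rho$. For fixed $h$, the $O(M)$ vectors $h'$ within distance $1$ of $\R h$ have $|h\wedge h'|\gg1$. The other $h'$ satisfy $\sum|h\wedge h'|^{-1}\ll M^{d-1}/|h|$. The total error is thus
\[
\ll K^2L^{-2}(M^{d+1}+M^{2d-2})\ll K^{2d}\xi^{-2}=(K\xi)^{-1}.
\]

Finally, for $\frac12\le s\le1$,
\[
\int_\Sp(1-s\chi_h)_+\,v\otimes v\,dv=\frac{(1-2s\rho|h|)_+^2}{sL|h|}\Big(\vol(\mathcal B^{d-1})(I-\hat h\otimes\hat h)+O(1/L)\Big).
\]
Sum this over $\pm h$, using $\sum_{0<|h|\le1/\rho}|h|^{-1}\ll\rho^{1-d}$. With \eqref{santalo} and \eqref{sandwich} we obtain \eqref{tail}, with error $O((K\xi)^{-1})$.

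The tail bound follows from Markov's inequality. For the last claim, integrate \eqref{tail} over $1\le\xi\le R$, and use the tail bound and $X_0=\rho^{d-1}\tau_0v_0+O(\rho^d)$.
\end{proof}

\subsection{Pairs of long flights}

\begin{prop}\label{propPairs}
For $k\ge1$ and $\xi\ge\xi'\ge1$,
\begin{equation}\label{pairs}
\mu(|X_0|>\xi,\ |X_k|>\xi')\ll\xi^{-1-\alpha}(\xi')^{-1}.
\end{equation}
If $\varphi,\psi$ are real functions with $|\varphi(z)|,|\psi(z)|\le|z|$, then $\sum_{k\ge1}|\Cov(\varphi(X_0),\psi(X_k))|\ll1$.
\end{prop}

\begin{proof}
The event $|X_k|>\xi'$ forces $v_k\in\cG_{L'}$, where $L'=\rho^{1-d}\xi'$. By Lemma \ref{lemCone}(i), this set satisfies the hypothesis of Corollary \ref{corCount} with $\Gamma\ll1/\xi'$.

The event $|X_0|>\xi$ confines $v_0$ to a set of volume $O(1/\xi)$. By Lemma \ref{lemTube}, it also forces $c_1\ll\xi^{-1/(2d-2)}$. Apply Corollary \ref{corCount} to the parallel beam with direction $v_0$, and sum over the types. This bounds the left side of \eqref{pairs} by $O(C^k\xi^{-1-1/(4d-4)}/\xi')$. So \eqref{pairs} holds for $k\le\nu\log\xi$, where $\nu>0$ is a small constant independent of $\rho$.

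For regular $H$ and $t\ge0$, Lemma \ref{lemCone}(i) and Corollary \ref{corCount} similarly give $\PP_H(|X_t|>\xi')\ll C^t/\xi'$. Decomposing according to the last regeneration time up to $j$, we obtain, uniformly in $j\ge0$,
\[
\PP_H(|X_j|>\xi')\ll\sum_{t\ge0}\min(\rho^{\alpha t},C^t/\xi')\ll(\xi')^{-1/2}.
\]
Now let $k>\nu\log\xi$. Conditioning at $\ft$ bounds the left side of \eqref{pairs} by $O(\xi^{-2}(\xi')^{-1/2}+\rho^{\alpha k})$. For small $\rho$ we have $\rho^{\alpha k}\le\xi^{-3}$, and \eqref{pairs} follows. By time reversal, it also holds with $X_0$ and $X_k$ exchanged.

Split $\varphi$ and $\psi$ into pieces supported on $|z|\le2$ and on $2^i<|z|\le2^{i+1}$, $i\ge1$. Consider two pieces, and let $i$ be the larger of their indices. Their covariance is $O(2^{-\alpha i})$ by \eqref{pairs} and the tail bound. It is also $O(4^i\vartheta^k)$ by Theorem \ref{thmMix}(i). The sum over all $k$ and all pairs of pieces is thus $\ll\sum_i(i+1)^22^{-\alpha i}\ll1$.
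\end{proof}

\section{Convergence to the limit processes}\label{secConv}

\subsection{Initial conditions}

\begin{lem}\label{lemInit}
For every $\eta>0$ there is $n_0$ such that the law of $(y_k)_{k\ge n_0}$ is within $\eta$ in total variation of its law under $\mu$. This holds for all admitted $\rho\le\rho_0$ in the macroscopic case, and for all sufficiently small $\rho$ in the microscopic case.
\end{lem}

\begin{proof}
For macroscopic data, let $\Lambda'$ be the density of $\Lambda$, and put
\[
\Lambda_\rho(q,v)=\rho^{d(d-1)}\sum_{m\in\cL}\Lambda'(\rho^{d-1}(q+m),v).
\]
The state at the first collision has a density with respect to $\mu$. Up to a bounded constant factor, it is
\begin{equation}\label{density}
\rho^{d-1}\int_0^{\tau_{-1}}\Lambda_\rho(\rho w_0-tv_{-1},v_{-1})\,dt .
\end{equation}
The linear map from $\Lambda'$ to \eqref{density} is bounded on $L^1$, uniformly in $\rho$. So we may assume that $\Lambda'$ is Lipschitz and compactly supported. Then $\Lambda_\rho$ is bounded and Lipschitz, uniformly in $\rho$. By the tail bound and \eqref{cyl}, the function \eqref{density} can be approximated in $L^1(\mu)$, to any given accuracy, by a bounded function of finitely many symbols. The bound and the number of symbols do not depend on $\rho$. The claim follows from Theorem \ref{thmMix}(i), which we proved for the symbols. We note also that the densities \eqref{density} are uniformly integrable.

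For microscopic data, $\lambda$ is within $o(1)$ in total variation of a measure whose density is constant on each cell, as $\rho\to0$. This measure is a mixture of sources at $q_0$. By \cite[Theorem 4.4]{MS10}, the rescaled length and the impact parameter of the first flight have an absolutely continuous limit law. If the first flight passes within $\eta'\rho$ of another scatterer, then for the radius $(1+\eta')\rho$ its impact parameter has modulus at least $1/(1+\eta')$. Applying the limit law to both radii, we see that with probability $1-o(1)$ we have $|y_0|\ge1$, the first collision is good, and the first margin is at least $\ve^\kappa$. The history at time $1$ is then regular, and Proposition \ref{propLoss} applies.
\end{proof}

\subsection{Proof of Theorem \ref{thmBG}}

Let $P_n^\rho$ and $P_n$ be the two laws compared in the theorem. Fix $\eta>0$, and take $n_0\ge1$ as in Lemma \ref{lemInit}. Since $S^\rho_{k+1}=X_k+O(\rho^d)$ for $k\ge1$, we have
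\[
d_{\rm LP}(P_n^\rho,P_{n_0}^\rho)\le2\eta+O_N(\rho^d)
\]
for all $n\ge n_0$ and all small $\rho$. Letting $\rho\to0$ with $n$ fixed gives $d_{\rm LP}(P_n,P_{n_0})\le2\eta$, by \cite{MS11}. Hence
\[
\sup_{n\ge0}d_{\rm LP}(P_n^\rho,P_n)\le\max_{n\le n_0}d_{\rm LP}(P_n^\rho,P_n)+4\eta+O_N(\rho^d).
\]
The maximum tends to $0$ by \cite{MS11}, and $\eta$ is arbitrary. \qed

\subsection{Proof of Theorem \ref{thmIP}}

Put $n=\lceil T/\bar\xi_\rho\rceil$. All limits below are uniform in $\rho\le\rho_0$.

\emph{Step 1: The stationary sums.} We show that, under $\mu$, the process
\[
s\mapsto(n\log n)^{-1/2}\,\Sigma_\rho^{-1/2}\sum_{k<sn}X_k,\qquad0\le s\le2,
\]
converges to standard Brownian motion.

Put $R=\sqrt n(\log n)^{1/4}$ and $\bar X_k=X_k1_{|X_k|\le R}$. By the tail bound, $\bar X_k=X_k$ for all $k\le2n$ with probability $1-o(1)$. By symmetry, $\bar X_k$ has mean zero. By Propositions \ref{propTail} and \ref{propPairs}, a sum of $l$ consecutive $\bar X_k$ has covariance matrix
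\begin{equation}\label{var}
l\big(\Sigma_\rho\log n+O(\log\log n)\big).
\end{equation}

Divide time alternately into long intervals of length $l=\lfloor\log^3n\rfloor$ and short intervals of length $l'=\lfloor\log^2n\rfloor$. By Theorem \ref{thmMix}(i), the sums over the long intervals may be replaced by independent copies, at a cost $O(n\vartheta^{l'})=o(1)$ in total variation. The same holds for the sums over the short intervals. By \eqref{var}, the latter have total variance $O(n)$. By Kolmogorov's inequality they are negligible.

Put $R'=\sqrt n/\log^4n$. By \eqref{pairs}, the probability that a given interval contains two terms larger than $R'$ is $O(l^2(R')^{-2-\alpha})$, which is $O(n^{-1-\alpha})$ after decreasing $\alpha$. Outside this event, the sum of $|\bar X_k|$ over the interval is at most $R+lR'\le2R=o(\sqrt{n\log n})$. On this event it is at most $lR$. Hence the fluctuations within the intervals are negligible, and the sums over the long intervals satisfy Lindeberg's condition. The claim follows from \eqref{var} and the invariance principle for triangular arrays of independent variables \cite{Pro}.

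\emph{Step 2: The time change.} We show that
\begin{equation}\label{lln}
\sup_{s\le2}\Big|\frac1n\sum_{k<sn}\rho^{d-1}\tau_k-s\bar\xi_\rho\Big|\to0\qquad\text{in $\mu$-probability.}
\end{equation}
By Propositions \ref{propTail} and \ref{propPairs}, the sum of the $|\bar X_k|$ has variance $O(n\log n)$, and the truncation changes the mean of each term by $O(1/R)$. The difference $\rho^{d-1}\tau_k-|X_k|$ is $O(\rho^d)$, and for given $y_k$ it is uniformly Lipschitz in $(w_k,w_{k+1})$. By \eqref{cyl} and Theorem \ref{thmMix}(i), its correlations are summable. This proves \eqref{lln} for fixed $s$, and uniformity in $s$ follows by monotonicity.

\emph{Step 3: The given initial data.} The total macroscopic length of any fixed number of initial segments is tight. This follows from the uniform integrability of \eqref{density} in the macroscopic case, and from \cite{MS11} in the microscopic case. By Lemma \ref{lemInit}, Step 1 therefore holds for the given data, and so does $\max_{k\le2n}|X_k|=o(\sqrt{n\log n})$ in probability.

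The estimate \eqref{lln} transfers to macroscopic data by uniform integrability. It transfers to microscopic data by Lemma \ref{lemInit}, since $\rho^{d-1}\tau_k=|X_k|+o(1)$ in that case.

By \eqref{motion}, the macroscopic displacement between two collisions differs from the corresponding sum of the $X_k$ by $O(\rho^d)$. By \eqref{lln}, the number of collisions up to time $sT$ is $sn+o(n)$ in probability, uniformly in $s\le1$. Since $n\log n\sim\bar\xi_\rho^{-1}\,T\log T$, the theorem follows. \qed

\end{document}
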